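# The Coulomb gap in electron glasses without mean-field approximation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density of states of the three-dimensional lattice Coulomb glass obeys $\rho(E)\le\alpha(E^2+T^2)$ at low energy and temperature, for every nonzero disorder strength and with a disorder-independent constant $\alpha$. We make no assumption about correlations or about the existence of a glass phase. The main step is to show that low-energy sites cannot form large clusters. This follows from a Coulomb blockade estimate in which rare frozen charges act as random gates.

---

Coulomb repulsion between localized electrons depletes the density of states (DOS) near the Fermi level [1]. Efros and Shklovskii (ES) observed that an occupied and an empty site with energies within $E$ of that level must lie at least $1/2E$ apart, and inferred $\rho(E)\lesssim E^2$ in three dimensions [2,3]. The inference neglects correlations [4], since stability against hops does not restrict two sites of the *same* occupation. Such sites do cluster in simulations [5], and this has been raised as an objection to the ES law [6].

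Müller and Ioffe [7] included correlations through a locator approximation for strong disorder. They obtained a quadratic gap and a tunneling DOS $\nu_0\sim T^2$ from the marginal stability of a replica symmetry breaking phase. This theory was developed further in Ref. [8]. Simulations disagree on whether that phase exists [9,10], and give gap exponents both below 2 [11] and at or above 2 [9]. To our knowledge, it has not been proved for this model that the DOS vanishes at the Fermi level at all.

Here we prove the quadratic upper bound for the model of Ref. [7] itself, at every disorder strength. We also bound the clustering, which the ES argument leaves open. We do not prove a matching lower bound. Indeed, polaron effects are expected to make the gap still harder at very low energies [3,12].

On a cube $\Lambda\subset\mathbb Z^3$ of side $L$ with open boundaries, let

$$H=\frac12\sum_{i,j}s_iJ_{ij}s_j+\sum_i\epsilon_is_i,\qquad s_i=\pm\frac12,\tag{1}$$

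with $J_{ij}=1/|i-j|$ and $J_{ii}=0$. The $\epsilon_i$ are independent centered Gaussians of standard deviation $W>0$. The symbols $\mathbb P,\mathbb E$ refer to the disorder together with the Gibbs state at temperature $T$, or the ground state if $T=0$. The local field is $h_i=\epsilon_i+\phi_i$, where $\phi=Js$. The DOS $\rho$ is the site average of the probability densities $\rho_i$ of the $h_i$.

**Theorem 1.** *For every $W>0$ and all $E$, $T\ge0$ and $L$,*

$$\rho(E)\le C_W\,(E^2+T^2+L^{-2/3}).\tag{2}$$

*Moreover, there are an absolute constant $\alpha$ and an energy $E_0(W)>0$ such that $\limsup_{L\to\infty}\rho(E)\le\alpha(E^2+T^2)$ whenever $|E|+T\le E_0(W)$.*

In particular, the tunneling DOS $\nu_0=T^{-1}\int\rho(h)[2\cosh(h/2T)]^{-2}dh$ is at most $C_WT^2$ in the thermodynamic limit.

To describe clustering, fix a power of two $R$ with $T\le1/R$ and $R\le L^{1/3}$. Call a site *soft* if $|h_i|\le1/R$. Cubes of sites are dyadic unless stated otherwise. Throughout, $B$ is a cube of side $R$ at distance at least $20L^{1/3}$ from the complement of $\Lambda$. For a cube $B'$ of side $r$, let $\mathcal N(B')$ count its sites with $|h_i|\le1/r$.

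**Theorem 2.** *For every integer $k\ge7$ there is a $C_k$, independent of $W$, such that for $R\ge R_0(W,k)$ and all $M\ge1$,*

$$\mathbb P(\mathcal N(B)\ge M)\le C_kM^{-k}.\tag{3}$$

Below, $c$ and $C$ may depend on $k$ and on an integer $m$, but not on $W$. Constants $C_W$ may also depend on $W$. We take $R$ large depending on $W,k,m$ only, and write $O(R^{-\infty})$ for quantities smaller than every power of $1/R$. It suffices to prove Theorem 2 for $T>0$, since the joint law converges in total variation as $T\to0$.

The first ingredient is a monotonicity property. Let $x_i=-2s_ih_i$ be the cost of flipping $s_i$. Given $s$, the joint density of the $x_i$ is proportional to the Gaussian density of $\epsilon$ times

$$\Big[\sum_{I\subset\Lambda}\exp\Big(-\frac1T\sum_{i\in I}x_i-\frac2T\sum_{i,j\in I}s_iJ_{ij}s_j\Big)\Big]^{-1}.\tag{4}$$

This factor is nondecreasing in every $x_i$. So is its $T=0$ version, the indicator that $s$ is the ground state.

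Theorem 1 follows from Theorem 2 and this property. Given $s$, compare the density at $h_i=E$ with its average over the adjacent window of larger $x_i$, of length $\min[\Delta,W^2/(|E-\phi_i|+W)]$. The Gaussian factor changes by at most a factor $e$ across this window. Hence, for every $\Delta>0$,

$$\rho_i(E)\le e\,\mathbb E\Big[\max\Big(\frac1\Delta,\frac{|\epsilon_i|+2W}{W^2}\Big);\ |h_i-E|\le\Delta\Big].\tag{5}$$

Letting $\Delta\to\infty$ gives $\rho_i\le8/W$. Now set $\Delta=\max(|E|+T,L^{-1/3})$. If $\Delta$ is not small, this already proves (2). Otherwise let $R$ be the largest power of two not exceeding $1/2\Delta$. Admissible cubes $B$ tile all but a fraction $CL^{-2/3}$ of $\Lambda$, and (3) gives $\mathbb E\mathcal N(B)\le C$. Thus (5) yields

$$\rho(E)\le C\Delta^{-1}R^{-3}+C_W\Delta^3+C_WL^{-2/3},$$

which proves both statements of Theorem 1.

Monotonicity also shows that soft sites come with many sites of somewhat higher energy. Let $B'\subset B$ have side $r=R/\lambda\ge R^{1/4}$, with $\lambda\ge2$. Then

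$$\mathbb P(B'\text{ has at least }a\text{ soft sites})\le\mathbb P(\mathcal N(B')\ge ca\lambda)+2^{-a}+O(R^{-\infty}).\tag{6}$$

To see this, condition on $s$ and on the set $I$ of sites in $B'$ with $|h_i|\le1/r$ and $|\phi_i|\le\sqrt r$. For these sites the Gaussian factor varies by at most 2 on $|x_i|\le1/r$. By (4), each is soft with probability at most $C/\lambda$, given all other $x_j$. If $|I|<ca\lambda$, the probability that $a$ of them are soft is at most $(eC|I|/a\lambda)^a\le2^{-a}$. A soft site outside $I$ requires $|\epsilon_i|\ge\sqrt r-1$, which accounts for the last term.

The second ingredient is Coulomb blockade. A region of size $r$ has charging energy of order $1/r$. Under a random gate voltage, it should therefore contain a soft site with probability of order $r/R$ at most. The next statement makes this precise for several regions at once, although the model contains no gates. Call a soft site $i\in B'$ *$K$-regular in $B'$* if $B'$ contains at most $K$ soft sites after $s_i$ is flipped.

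**Proposition 3.** *Fix $m$, and let $R$ be large. Let $B_1,\dots,B_m\subset B$ be cubes of side $r\in[R^{1/4},R/16m]$, at mutual distances at least $16mr$. For $K\ge1$, the probability that every $B_l$ contains a $K$-regular soft site is at most*

$$C\,[\,r\,(R^{-1}+T\ln K)\,]^m.\tag{7}$$

This is an analogue of the Wegner and Minami estimates of localization theory [13]. The proof is given in the appendices.

We now derive Theorem 2. The idea is that (7) confines the soft sites to few subcubes, while (6) turns a crowded subcube into a larger cluster at a smaller scale.

Let $\Gamma(R)\le R^{3k}$ be the supremum of $M^k\,\mathbb P(\mathcal N(B)\ge M)$ over all admissible $M,L,T,B$. Let $\Gamma'$ be the maximum of $\Gamma(r)$ over $R^{1/4}\le r<R$. We show that, for large $R$,

$$\Gamma(R)\le C+\Gamma'/2.\tag{8}$$

By induction $\Gamma$ is then bounded, and $\limsup\Gamma\le2C$, which is Theorem 2.

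We may assume $M_0\le M\le R^3$, with $M_0=M_0(k)$ large. Let $q$ be the largest power of two with $q^{192}\le M$, and put

$$\lambda=q^{48},\qquad r_j=R/q^j,\qquad K=M^2e^{1/RT},\qquad m=64k+48.$$

Consider the subcubes of $B$ with sides $r_j$, $7\le j\le48$. There are at most $42\lambda^3$ of them, and $r_{48}\ge R^{1/4}$.

(i) Flipping a soft site changes the Gibbs weight by at most a factor $e^{1/RT}$. A subcube $B'$ therefore contains an irregular soft site with probability at most

$$e^{1/RT}\,\mathbb E[\mathcal N(B');\,\mathcal N(B')>K]\le2\Gamma'M^{2-2k}.$$

The sum over subcubes is at most $\Gamma'M^{-k}/4$.

(ii) We have $r_j(R^{-1}+T\ln K)\le q^{-7}(2+2\ln M)\le q^{-6}$. Consider the event that, for some $j$, a cube of side $r_{j-1}$ contains $m$ cubes of side $r_j$, separated by $16mr_j$ and each containing a regular soft site. By (7), its probability is at most $C\lambda^3q^{3m}q^{-6m}\le CM^{-k}$.

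(iii) Outside these events, each cube of side $r_{j-1}$ has at most $Cm^4$ subcubes of side $r_j$ containing soft sites. All soft sites then lie in at most $q^{18}(Cm^4)^{42}\le\sqrt\lambda$ cubes of side $r_{48}$. If $\mathcal N(B)\ge M$, one of these holds at least $M/\sqrt\lambda$ soft sites. By (6), this has probability at most

$$\lambda^3\big[\Gamma'(cM\sqrt\lambda)^{-k}+2^{-\sqrt M}+O(R^{-\infty})\big]\le(\Gamma'/4+C)M^{-k},$$

where we used $k\ge7$. Adding the three contributions gives (8).

In conclusion, the equilibrium DOS of the lattice Coulomb glass vanishes at least quadratically, whether or not the model has a glass transition. The number of sites with $|h_i|\le E$ in a volume $E^{-3}$ has bounded moments for $E\ge T$, so clustering can change only the prefactor of the ES bound. Fitted exponents below 2 cannot describe the asymptotic DOS of (1). Marginal stability is thus not needed to establish the gap, although it may decide whether the bound is saturated. That question remains open, as does the existence of the transition. Our constants are far from optimal, and we have not estimated $E_0(W)$.

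## Appendix A: Coulomb blockade of several regions

Shifting the site energies by an amount of order one throughout a region of size $r$ costs a Gaussian weight $e^{-O(r^3/W^2)}$. We instead produce the shift with charges frozen on sites of large $|\epsilon_i|$. The underlying physical ideas are screening on average [14] and the random offset charges of granular arrays [15].

Let $\Lambda_0$ be the cube of side $20R$ concentric with $B$. Put $z=(4R,0,0)$ and $A=2\ln R$. A *gate* is a potential $v=J[f-f(\cdot-z)]$, with $f$ supported in $B$ and $\|f\|_2\le2R^{-1/8}$.

**Lemma 4.** *Fix $N$. Using auxiliary randomness independent of $s$ given $\epsilon$, one can construct a set $S\subset\Lambda_0$, values $\bar s_y=\pm\frac12$ on $S$, and a collection of random variables, called the data, that determines $S$. Put $X=(\epsilon+J\bar s)|_{\Lambda\setminus S}$. With probability $1-O(R^{-\infty})$ the following hold.*

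*(a) On $S$ we have $s_y=\bar s_y$ and $|h_y|>1$. On $\Lambda_0$ we have $|h_j|\le A$.*

*(b) The set $S$ fills at most a quarter of any cube of side at least $R^{1/4}$.*

*(c) For every function $F$ with $|F|\le1$, all gates $v_1,\dots,v_N$ and all $u$,*

$$\big|\partial_{v_1}\cdots\partial_{v_N}\,\mathbb E[F(X+u)\mid\text{data}]\big|\le R^{-N/20},\tag{A1}$$

*where the derivatives act on $u$.*

The lemma is proved in Appendix C. To deduce Proposition 3, take $N=40m$ and fix data satisfying (b) and (c).

Conditioned on $s=\bar s$ on $S$, the remaining spins have the Gibbs law with site energies $X$. In this reduced system, let $\mathcal A$ be the event that every $B_l\setminus S$ contains a $K$-regular soft site and that $|h_j|\le A$ on $\Lambda_0\setminus S$. Let $F(X)$ be its Gibbs probability. By (a), it suffices to bound $\mathbb E[F(X)\mid\text{data}]$.

Spread a charge $r$ uniformly over the sites $j\in B_l$ with $j,j+z\notin S$, and call it $f_l$. By (b), this defines a gate $v_l$, and

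$$|v_l|\le C,\qquad v_l\ge\tfrac12\ \text{ on }B_l,\qquad|v_l|\le\tfrac1{16m}\ \text{ on }B_{l'}\quad(l'\ne l).\tag{A2}$$

We first show that, for every $X$,

$$\frac1{(2A)^m}\int_{[-A,A]^m}F\Big(X+\sum_lt_lv_l\Big)\,dt\le C[r(R^{-1}+T\ln K)]^m.\tag{A3}$$

Let $\mu_t$ be the reduced Gibbs measure with these site energies. The variable conjugate to $t_l$ is

$$\Psi_l=\sum_{i\notin S}v_l(i)s_i=\sum_j[f_l(j)-f_l(j-z)]\Big[h_j-X_j-\sum_{l'}t_{l'}v_{l'}(j)\Big].$$

On $\mathcal A$, it lies in a $t$-independent interval of length $CrA$. Partition the space of $\Psi\in\mathbb R^m$ into cubic bins of side $\vartheta=1/32m$. At most $(CrA)^m$ bins are compatible with $\mathcal A$.

Suppose that $\mu_t(\mathcal A,\Psi\in Q)\ge\varepsilon$ for a bin $Q$. Flipping a regular soft site in $B_l$ is at most $K$-to-one, and lowers the weight by at most a factor $e^{1/RT}$. Hence there is a bin $Q_l$, at bounded distance from $Q$, with

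$$\mu_t(\Psi\in Q_l)\ge\varepsilon'=\varepsilon e^{-1/RT}/CK.$$

Its offset $d^{(l)}$ from $Q$ agrees with $\pm(v_{l'}(i))_{l'}$, for some $i\in B_l$, to within $\vartheta$ in each coordinate. Only $C$ tuples $(Q_1,\dots,Q_m)$ are possible.

Suppose $t$ and $t'$ give the same tuple. The ratio $\mu_{t'}/\mu_t$ is proportional to $e^{-(t'-t)\cdot\Psi/T}$. Each of $Q$ and $Q_l$ has probability between $\varepsilon'$ and 1 under both measures. Comparing these two bins gives

$$|(t'-t)\cdot d^{(l)}|\le2T\ln(1/\varepsilon')+\vartheta\|t'-t\|_1.$$

Choose $l$ to maximize $|t'_l-t_l|$. By (A2), $\|t'-t\|_\infty\le6T\ln(1/\varepsilon')$. The set of $t$ with $\mu_t(\mathcal A,\Psi\in Q)\ge\varepsilon$ therefore has volume at most $C[R^{-1}+T\ln(CK/\varepsilon)]^m$. Integrating over $0<\varepsilon<1$, using $T\le1/R$, and summing over $Q$ proves (A3).

It remains to pass from the average to $t=0$. By (A1), the nonnegative function $\bar F(t)=\mathbb E[F(X+\sum t_lv_l)\mid\text{data}]$ differs from its Taylor polynomial of degree $N-1$ by at most $(mAR^{-1/20})^N\le R^{-m}$ on $[-A,A]^m$. By equivalence of norms and scaling, the value of such a polynomial at the center of a cube is at most $C$ times its mean absolute value there. Thus $\bar F(0)$ is at most $C$ times the right side of (A3), plus $CR^{-m}$. This proves Proposition 3.

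## Appendix B: A maximum principle for the potential

We need to know that a large $|\epsilon_y|$ freezes its site. We use a maximum principle, a familiar tool for Coulomb gases (see, e.g., Ref. [16]).

Put $\theta_j=\max(0,-x_j)$ and $d_j=\min[\mathrm{dist}(j,\Lambda_0),L^{1/3}]$. Flipping $s_j$ shows that $\mathbb P(\theta_j>a)\le e^{-a/T}$. So, with probability $1-O(R^{-\infty})$,

$$\theta_j\le1+d_j,\qquad|\epsilon_j|\le\ln R+d_j\qquad\text{for all }j\in\Lambda.\tag{B1}$$

**Lemma 5.** *There are absolute constants $a_0,c_0,c_1>0$ with the following property. Assume (B1), and let $y\in\Lambda_0$, $a_0\le a\le\ln R$ and $\ell=c_0\sqrt a$. If $|\phi_y|>a$, then some ball of radius $\ell$ contains at least $c_1\ell^3$ sites with*

$$|\epsilon_j|\ge a/2+|j-y|^2/4.\tag{B2}$$

*Proof.* By symmetry assume $\phi_y>a$. Smear each charge with a smooth radial probability density $\chi_\ell$ supported in a ball of radius $\ell$, and let $\Phi$ be the resulting potential on $\mathbb R^3$. Then

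$$\nabla^2\Phi(x)=-4\pi\sum_js_j\chi_\ell(x-j)$$

is bounded, and Newton's theorem gives $|\Phi(j)-\phi_j|\le C\ell^2$. By Harnack's inequality, a function with bounded Laplacian stays within $C\ell^2$ of its global maximum on the ball of radius $\ell$ about a maximizer.

A positive maximum of $\Phi$ is attained within $\ell$ of an occupied site, since $\Phi$ is subharmonic elsewhere and vanishes at infinity. Occupied sites satisfy $\phi_j\le|\epsilon_j|+\theta_j$. Hence $\sup\Phi\le2L^{1/3}+C\ln R$.

It follows that $V(x)=\Phi(x)-|x-y|^2/2$ attains its maximum at a point $x^*$ within $L^{1/3}$ of $y$, well inside $\Lambda$. There $\nabla^2\Phi\le3$, so for large $\ell$

$$\sum_{j\text{ occupied}}\chi_\ell(x^*-j)\ge\frac12\sum_j\chi_\ell(x^*-j)-\frac3{4\pi}\ge\frac14.$$

Thus at least $c_1\ell^3$ occupied sites lie within $\ell$ of $x^*$. Harnack's inequality and $V(x^*)\ge V(y)$ give $\phi_j\ge a+|j-y|^2/2-C\ell^2$ on these sites. Since $|\epsilon_j|\ge\phi_j-1-|j-y|$ there, (B2) follows for small $c_0$. ∎

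A ball has at most $2^{C\ell^3}$ subsets. A given set of $c_1\ell^3$ sites satisfies (B2) with probability at most $\exp[-\sum_j(a^2+|j-y|^4)/C_W]$. Summing over balls, the conclusion of the lemma has probability at most

$$\exp(-a^{7/2}/C_W)\qquad(a\ge C_W).\tag{B3}$$

This estimate survives halving the term $a/2$ in (B2), shifting the variables by bounded amounts, or disregarding $C\ell$ sites in each ball. In particular, with probability $1-O(R^{-\infty})$,

$$\max_{\Lambda_0}|\phi|\le(\ln R)^{1/3}.\tag{B4}$$

## Appendix C: Frozen charges as random gates

We now prove Lemma 4. Write $\epsilon=\xi+\xi'+\eta$, a sum of independent centered Gaussian white noises.

- The noise $\xi'$ has standard deviation $W'=W/40$.
- The noise $\eta$ is a sum of $Nn_1$ independent noises of variance $\tau^2=\sqrt{\ln\ln R}/\ln R$, with $n_1$ fixed below.
- The noise $\xi$ carries the remaining variance, which is at least $W^2/2$.

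Put $U_n=\frac W4\sqrt{\ln(n+\ln R)}$. Call a configuration *typical* if (B1) and (B4) hold and $|\eta_j|\le U_0/16$ on $\Lambda_0$. This has probability $1-O(R^{-\infty})$. A *coin* is a fair random variable with values $\pm\frac12$.

For an oriented edge $e$ of length 1 or 2, let $w_e=J(\delta_{e^+}-\delta_{e^-})$ be its dipole potential. Then

$$|w_e(x)|\le\frac C{(1+|x-e|)^2},\qquad\sum_x|w_e(x)w_{e'}(x)|\le\frac C{1+|e-e'|}.\tag{C1}$$

We measure shifts of the site energies by the norm

$$\|u\|_*=\inf\Big\{\|u_0\|_2+\|P\|_2:\ u=u_0+\sum_eP_ew_e\Big\},$$

where $e$ runs over nearest-neighbor edges of $\Lambda_0$.

### Frozen monopoles

We first construct two-state objects whose states differ by a spread-out unit charge. The second moment method used here is modeled on the treatment of perturbed lattices by Peres and Sly [17].

Let $b$ be the power of two in $[R^\gamma,2R^\gamma)$, with $\gamma>0$ fixed below. Tile $B$ and $B+z$ by *cells* of side $b^3$. Consider one cell $\mathcal C$, with the origin at its center.

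The $n$th *shell* consists of the points $2x$ with integers $x_i\ge0$ and $x_1+x_2+x_3=n$. Pólya's urn with three colors defines a random path from the origin whose $n$th point is uniform on the $n$th shell [18]. It uses an edge $e$ with probability $P_e\le C(1+|e|)^{-2}$.

Choose edges $e_0,\dots,e_{b-1}$ *independently*, with $e_n$ distributed as the step from shell $n$ to shell $n+1$. Put

$$\pi=\delta_0+\sum_{n<b}(\delta_{e_n^+}-\delta_{e_n^-}),\qquad\bar\pi=\mathbb E\pi,\qquad\zeta=J(\pi-\bar\pi)=\sum_{n<b}(w_{e_n}-\mathbb Ew_{e_n}).$$

Then $\pi$ takes values $0,\pm1$ and has at most two nonzero sites per shell. Its mean $\bar\pi$ is uniform on shell $b$. By (C1),

$$\|\zeta\|_\infty\le C,\qquad\|\zeta\|_2\le Cb,\qquad\|\zeta1_{\mathcal C^c}\|_2\le Cb^{-1/2}.\tag{C2}$$

Given $\pi$, draw $\xi,\xi'$ in the cell from their true law, except that $|\xi_y|$ is conditioned to exceed $U_n$ at each $y\in\operatorname{supp}\pi$ in shell $n$. From this sample form two *versions* $\sigma=\pm\frac12$. In version $\sigma$, give $\xi_y$ the sign of $-\sigma\pi_y$ on $\operatorname{supp}\pi$, and replace $\xi'$ by $\xi'-\sigma\zeta$ in $\mathcal C$. Signs of $\xi$ off the sublattice $2\mathbb Z^3$ are not part of the sample and remain independent.

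Call the sample *frozen* if, in both versions and for every $y\in\operatorname{supp}\pi$ in shell $n$:

- $|\xi'_y|\le U_n/4$;
- no ball of radius $\ell=c_0\sqrt{U_n/4}$ contains $c_1\ell^3$ sites of $\mathcal C$ with $|\xi_j|+|\xi'_j|\ge U_n/16+|j-y|^2/4$.

A ball of radius $\ell$ contains at most $C\ell$ sites of $\operatorname{supp}\pi$. By (C2) and (B3), the sample fails to be frozen with probability at most

$$C\sum_n\big[e^{-U_n^2/50W'^2}+e^{-U_n^{7/2}/C_W}\big]\le C\sum_n(n+\ln R)^{-2}=o(1).$$

Suppose that version $\sigma$ of a frozen sample occurs in a typical configuration. By (B1), sites outside $\mathcal C$ cannot satisfy (B2) for $y\in\operatorname{supp}\pi$. Lemma 5 then gives $|\phi_y|\le U_n/4$. Thus $|h_y|\ge7U_n/16>1$, and $h_y$ has the sign of $\xi_y$. Since $\theta_y\le1$, this forces $s_y=\sigma\pi_y$.

Next we compare the versions with the true law. Inner products in this comparison are taken over $\mathcal C$. Put

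$$\psi(y)=e^y-1-y,\qquad Y_e=\frac{\langle\zeta,w_e\rangle}{2W'^2},\qquad\Sigma(\pi)=\sum_eP_e\psi(Y_e),$$

where $e$ ranges over the possible first $b$ steps. Apply the inequality $\mathbb Ee^{Y-\mathbb EY}\le e^{\mathbb E\psi(Y)}$ to each independent edge of $\pi$. With (C1), this gives

$$\mathbb E\psi(Y_e)=\mathbb Ee^{Y_e}-1\le\exp\Big[C_W\sum_{e'}\frac{P_{e'}}{(1+|e-e'|)^2}\Big]-1\le\frac{C_W}{1+|e|}.$$

Hence $\mathbb E\Sigma\le C_W\ln b$. We restrict the sampling to $\Sigma\le10C_W\ln b$, which loses probability at most $1/10$.

Let $\mathcal L_\sigma$ be the density of the restricted law of version $\sigma$ with respect to the true law. Let $\pi'$ be an independent copy of $\pi$, with corresponding $\zeta'$. Gaussian integration gives

$$\mathbb E\mathcal L_\sigma^2\le\mathbb E_{\pi,\pi'}\Big[1_{\Sigma(\pi)\le10C_W\ln b}\ e^{\langle\zeta,\zeta'\rangle/4W'^2}\prod_{y\in\operatorname{supp}\pi\cap\operatorname{supp}\pi'}p_y^{-1}\Big].\tag{C3}$$

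Here $p_y=\mathbb P(\xi_y>U_n)\ge c(n+\ln R)^{-1/8}$ for $y$ in shell $n$.

Fix $\pi$. The same inequality, now applied to the edges of $\pi'$, gives $\mathbb E_{\pi'}e^{\langle\zeta,\zeta'\rangle/2W'^2}\le e^{\Sigma(\pi)}$. The edge $e'_n$ touches $\operatorname{supp}\pi$ with probability at most $C(n+1)^{-2}$, so

$$\mathbb E_{\pi'}\prod p_y^{-2}\le\prod_n\Big[1+\frac{C(n+1+\ln R)^{1/2}}{(n+1)^2}\Big]\le e^{C\sqrt{\ln R}}.$$

By Cauchy–Schwarz, (C3) is at most $\Xi=b^{C_W}$ for large $R$, with an exponent depending only on $W$.

Restrict further to frozen samples for which $\mathcal L_\sigma\le10\Xi$ in both versions. Markov's inequality shows that mass at least $1/2$ remains. The remaining law of each version is at most $10\Xi$ times the true law. We can therefore subtract $1/10\Xi$ times the average of these two laws from the true law and retain a nonnegative measure.

Consequently, **the true law of a cell can be generated as follows.** With probability at least $b^{-C_1}$, where $C_1$ is an integer depending only on $W$, the cell is *active*. In that case a frozen sample is drawn, and an independent coin $\sigma$ selects its version. Otherwise the cell is drawn from the remaining measure.

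If the sites of $\operatorname{supp}\pi$ are put into $S$ with $\bar s=\sigma\pi$, the coin contributes $\sigma u_{\mathcal C}$ to $X$, where

$$u_{\mathcal C}=J\pi-\zeta1_{\mathcal C}=J\bar\pi+\zeta1_{\mathcal C^c}.\tag{C4}$$

Tile $B$ by *blocks* of side $D=b^{C_1+4}$. Fix $\gamma$ so that $D\le R^{1/100}$, and set $n_1=\lceil10/\gamma\rceil$. Call a pair $p=(\mathcal C,\mathcal C+z)$ *usable* if both cells are active and their coins are opposite. A block contains $b^{3C_1+3}$ cells, and each gives a usable pair with probability at least $b^{-2C_1}/2$. So every block has $N$ usable pairs with probability $1-O(R^{-\infty})$.

Select $N$ usable pairs in each block and put their frozen sites into $S$. Each selected pair retains one coin $\sigma_p$, which multiplies $u_p=u_{\mathcal C}-u_{\mathcal C+z}$. We claim that

$$\|u_p\|_*\le Cb^{-1/2}.\tag{C5}$$

Indeed, transport each of the two charges $\bar\pi$ from shell $b$ to shell $R$ along the urn flow. Join the two outer shells by straight lines parallel to $z$. The resulting flow has squared $\ell^2$ norm at most $C/b$. The remaining terms of (C4) are bounded by (C2).

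### Frozen dipoles

Fix a periodic family of disjoint nearest-neighbor edges that avoid $2\mathbb Z^3$ and include all three directions. Call such an edge *usable* if the values of $\xi$ at its ends have opposite signs and, at both ends,

$$|\xi|>(\ln R)^{2/5},\qquad|\xi'|\le\tfrac14(\ln R)^{2/5}$$

for all values of the coins $\sigma_p$. By (C2), the condition on $\xi'$ holds whenever its actual value satisfies $|\xi'|\le1$. In a typical configuration, both ends of a usable edge have $|h_y|>1$ and $s_y=-\frac12\operatorname{sgn}\xi_y$.

Tile $\Lambda_0$ by cubes whose side $D_1$ is within a factor two of $\exp[(\ln R)^{9/10}]$, so that $D_1=R^{o(1)}$. The sufficient condition above holds independently for each edge, with probability at least $\exp[-C_W(\ln R)^{4/5}]$. Thus, with probability $1-O(R^{-\infty})$, each cube has $Nn_1$ usable edges in each direction. Select these edges and put their ends into $S$. The orientation of each selected dipole is a further independent coin $\sigma_e$.

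Parts (a) and (b) of Lemma 4 now follow. The *data* consist of all the variables used to generate $\epsilon$, except $\eta$ and the coins of the selected pairs and edges. Given the data,

$$X=X_0+\eta+\sum_e\sigma_ew_e+\sum_p\sigma_pu_p\qquad\text{on }\Lambda\setminus S,\tag{C6}$$

with $X_0$ fixed and all remaining random variables independent. Expectations below are conditional on the data.

Split the second and third terms of (C6) into $Nn_1$ independent *layers*. A layer $Y$ consists of one noise $\eta^0$ of variance $\tau^2$ and one selected edge per direction in each cube of side $D_1$. We claim that for every $u$ there is a function $Z_u$ of the layer variables such that, for all bounded $F$,

$$\partial_u\mathbb EF(Y+\cdot)=\mathbb E[F(Y+\cdot)Z_u],\qquad(\mathbb EZ_u^2)^{1/2}\le R^{o(1)}\|u\|_*.\tag{C7}$$

For the part $u_0$ in the definition of $\|u\|_*$, Gaussian integration by parts gives $Z=\langle u_0,\eta^0\rangle/\tau^2$, of norm $\|u_0\|_2/\tau$.

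For an edge $e$ of the layer, put $g_e=\langle w_e,\eta^0\rangle/\tau^2$ and $\mathcal E_\pm=\exp(\pm g_e-\frac12\mathbb Eg_e^2)$. Multiplication by $\mathcal E_\pm$ shifts $\eta^0$ by $\pm w_e$, which has the same effect on $Y$ as reversing the coin. Hence

$$n_e=1_{\sigma_e<0}(\mathcal E_++1)-1_{\sigma_e>0}(\mathcal E_-+1)$$

is orthogonal to every function of $Y$, and $Z_e=g_e-n_e$ represents $\partial_{w_e}$. Its average over $\sigma_e$ is $g_e-(\mathcal E_+-\mathcal E_-)/2$. For $e\ne e'$ this yields

$$\mathbb EZ_eZ_{e'}=\sinh c_{ee'}-c_{ee'},\qquad c_{ee'}=\langle w_e,w_{e'}\rangle/\tau^2.$$

The term linear in $c_{ee'}$ has cancelled. By (C1) and $e^{C/\tau^2}=R^{o(1)}$, we obtain

$$|\mathbb EZ_eZ_{e'}|\le R^{o(1)}(1+|e-e'|)^{-3},$$

and the same bound holds for $e=e'$. The row sums are $R^{o(1)}$. This proves (C7) for combinations of the layer's own edges.

For general $\sum P_ew_e$, move each coefficient to the parallel layer edge $e^*$ in its cube. This increases $\|P\|_2$ by at most a factor $CD_1^{3/2}$. The remainder has kernel

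$$|w_e-w_{e^*}|(x)\le CD_1^3(1+|x-e|)^{-3}.$$

By Young's inequality its $\ell^2$ norm is at most $CD_1^3\ln R\,\|P\|_2$. (Use the $\ell^1$ norm of the kernel up to distance $R$, and its $\ell^2$ norm beyond.) The remainder can thus be absorbed in $u_0$, which proves (C7).

### Imitating a gate

Split the random part of (C6) into $N$ independent *groups*. Each consists of $n_1$ layers and one selected pair per block. It suffices to show that a single group $\mathcal Y$ satisfies

$$|\partial_v\mathbb EF(\mathcal Y+\cdot)|\le R^{-1/20}\|F\|_\infty\tag{C8}$$

for every gate $v$. Applying one derivative to each group then gives (A1).

Let $v=J[f-f(\cdot-z)]$ and $|F|\le1$. Let $a_p$ be the total charge of $f$ in the block of $p$, so that $\|a\|_2\le D^{3/2}\|f\|_2$ and $\|a\|_1\le R^2$. Then

$$\Big\|v-\sum_pa_pu_p\Big\|_*\le CD^3\|f\|_2.\tag{C9}$$

To see this, first transport the charge in each block to the center of the selected cell, and likewise in $B+z$. This requires a flow of norm at most $CD^3\|f\|_2$. By (C4), $u_{\mathcal C}$ differs from the potential of that central unit charge by at most $2b$ unit dipoles in $\mathcal C$ and by $\zeta1_{\mathcal C}$. Different cells are disjoint, so these differences contribute at most $Cb\|a\|_2$. By (C7), the derivative along the vector in (C9) is at most $R^{o(1)}D^3\|f\|_2$.

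It remains to treat $\sum a_pu_p$. Let $g$ be the average of $F$ over the $n_1$ layers, viewed as a function of real variables $\sigma_p$. For $j\le n_1$, apply (C7) to $j$ different layers. By (C5), $\partial_p^jg$ is the layer average of $FZ_{p,j}$, where $Z_{p,j}$ is independent of the pair coins and

$$(\mathbb EZ_{p,j}^2)^{1/2}\le\kappa^j,\qquad\kappa=R^{-\gamma/3}.$$

For a function of one variable, the Euler–Maclaurin formula reads

$$\tfrac12\big[g'(\tfrac12)+g'(-\tfrac12)\big]=\sum_{j<n_1}\beta_j\big[g^{(j)}(\tfrac12)-g^{(j)}(-\tfrac12)\big]+O\big(\sup|g^{(n_1)}|\big),$$

where $\sum\beta_jx^j=\frac x2\coth\frac x2$. It is exact for polynomials of degree below $n_1$, and Taylor's theorem gives the remainder. Applying it to each $\sigma_p$ gives

$$\sum_pa_p\,\mathbb E\,\partial_pg=4\sum_{j<n_1}\beta_j\,\mathbb E\Big[F\sum_pa_p\sigma_pZ_{p,j}\Big]+O(\|a\|_1\kappa^{n_1}).$$

The variables $\sigma_pZ_{p,j}$ are orthogonal for different $p$. The right side is therefore at most $C_W(\|a\|_2+R^{-1})$ in absolute value.

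Altogether,

$$|\partial_v\mathbb EF|\le R^{o(1)}D^3R^{-1/8}+C_WR^{-1}\le R^{-1/20}.$$

This proves (C8) and completes the proof of Lemma 4.
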